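\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{THM}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\title[Zero estimates with the optimal constant]{Zero estimates with the optimal constant on commutative algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multiplicity and interpolation estimates of transcendence theory agree with a count of parameters up to constant factors. We show that these factors can be taken to be $1+o(1)$, on any commutative algebraic group, in two situations: high order of contact with a dense one-parameter subgroup, and vanishing on large boxes of a well distributed finitely generated subgroup, where well distribution is taken in the strict sense. As an application we determine asymptotically the largest multiplicity of an exponential sum in several variables with frequencies in such a box.
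\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Counting conditions}
Let $G$ be a connected commutative complex algebraic group of dimension $g\ge1$. Fix a smooth projective compactification $X$ of $G$ to which the action of $G$ extends (see \cite{Serre} for its existence), and a very ample line bundle $L$ on $X$. Write $e$ for the degree of $X$ with respect to $L$, and set
\[
h(n)=h^0(X,L^n)=\frac{e}{g!}\,n^g+O(n^{g-1}),\qquad \nu(\ell)=\left(\frac{g!\,\ell}{e}\right)^{1/g}.
\]
A finite subscheme $Z\subset G$ is \emph{independent in degree $n$} if the restriction map $H^0(X,L^n)\to H^0(Z,L^n)$ is surjective. Let $\sigma(Z)$ be the least $n\ge0$ for which this happens, and let $\alpha(Z)$ be the least $n$ for which a nonzero section of $L^n$ vanishes on $Z$. If $Z$ has length $\ell$, linear algebra gives
\begin{equation}\label{E:trivial}
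\alpha(Z)\le \nu(\ell)+O(1)\qquad\text{and}\qquad \sigma(Z)\ge \nu(\ell)-O(1).
\end{equation}

Transcendence proofs need inequalities in the opposite direction, for schemes built from the group law. Lower bounds for $\alpha$ are the zero and multiplicity estimates of Masser \cite{M81}, Masser--W\"ustholz \cite{MW}, Philippon \cite{Ph} and W\"ustholz \cite{Wu}. Upper bounds for $\sigma$ are the interpolation estimates of Masser \cite{M83}, Fischler \cite{Fi} and Fischler--Nakamaye \cite{FN}. When no algebraic subgroup is an obstruction, these results give $c_1\nu(\ell)\le\alpha(Z)$ and $\sigma(Z)\le c_2\nu(\ell)$.

They leave open whether the count of parameters is asymptotically correct, that is, whether $c_1$ and $c_2$ can be taken to be $1+o(1)$. The zero estimates rest on B\'ezout's theorem, so they compare $\ell$ with the degree $en^g$, which is about $g!$ times $h(n)$. For some sets this loss is real. The subgroup $\mu_n^g\subset \mathbb G_m^g\subset\mathbb P^g$ has $n^g\sim g!\,h(n)$ points and lies on a hypersurface of degree $n$. We prove that there is no loss in the two basic cases.

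\subsection{Contact with a one-parameter subgroup}
Let $v$ be an invariant vector field on $G$ such that $\exp(\C v)$ is Zariski dense. For a section $s$ of $L^n$ and $x\in G$, let $\ord_x s$ be the order at $t=0$ of $t\mapsto s(x+\exp tv)$. Given a finite set $\Sigma\subset G$ and $T:\Sigma\to\Z_{\ge0}$, the conditions $\ord_xs\ge T(x)$ define a subscheme $Z(T)$ of length $\sum T(x)$.

\begin{THM}\label{T:flow}
Let $\Sigma\subset G$ be any nonempty finite set.
\begin{enumerate}
\item Every nonzero $s\in H^0(X,L^n)$ satisfies
\[
\sum_{x\in\Sigma}(\ord_x s+1)\le h\bigl(n+\sigma(\Sigma)+1\bigr).
\]
\item If $n>\sigma(\Sigma)$ and $\sum T(x)\le h(n-\sigma(\Sigma)-1)$, then $Z(T)$ is independent in degree $n$.
\end{enumerate}
\end{THM}

Both statements are asymptotically optimal as soon as $\sigma(\Sigma)=o(n)$. For example, the largest contact at a given point lies between $h(n)-1$ and $h(n+1)-1$.

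For one point of a linear group this is classical, since the sections then solve a linear differential equation with constant coefficients. Shidlovsky's lemma also has the count of parameters as its main term \cite{BB}, but it concerns linear systems, and the degree in $t$ must be large compared with the order of the system. For nonlinear vector fields, the estimates of Nesterenko \cite{Ne} and Binyamini \cite{Bi} give the order of growth $n^g$ with a larger constant.

\subsection{Finitely generated subgroups}
Let $\Gamma\subset G$ be a free abelian group with basis $\gamma_1,\dots,\gamma_\rho$, $\rho\ge1$. For an integer $S\ge0$ put $\Gamma(S)=\{\sum n_i\gamma_i : |n_i|\le S\}$. We call $\Gamma$ \emph{stable} if
\begin{equation}\label{E:stable}
\frac{\rank(\Gamma\cap H)}{\dim H}<\frac{\rho}{g}
\end{equation}
for every connected algebraic subgroup $H\ne 0,G$. This is the strict form of the usual condition that $\Gamma$ be well distributed, and it forces $\Gamma$ to be Zariski dense. It holds for every $\Gamma$ in a simple abelian variety, for every dense cyclic group, and for $\rho>g$ vectors of $\C^g$ with algebraically independent coordinates.

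\begin{THM}\label{T:box}
Suppose that $\Gamma$ is stable and set $\eta=1/(12\rho g^2)$. Let $S\ge1$, and let $Y$ be a subscheme of $G$ supported at the origin, of length $1\le\lambda\le S^\eta$. Then, for $Z=Y+\Gamma(S)$ and $\ell=\lambda(2S+1)^\rho$, both $\alpha(Z)$ and $\sigma(Z)$ are
\[
\bigl(1+O(S^{-\eta})\bigr)\,\nu(\ell).
\]
The implied constant depends only on $X$, $L$ and $\rho$.
\end{THM}

The case $\lambda=1$ is the optimal form of the zero and interpolation estimates without multiplicities. Other choices of $Y$ allow any fixed multiplicity along any subspace of the Lie algebra. Strictness in \eqref{E:stable} cannot be dropped: for $\Z^2\subset\C^2\subset\mathbb P^2$ we have $\alpha(\Gamma(S))=2S+1=\nu(\ell)/\sqrt2$.

Together the two theorems settle the question for one derivation, with no restriction on the relative size of the parameters.

\begin{THM}\label{T:both}
Suppose that $\Gamma$ is stable and $\exp(\C v)$ is Zariski dense. For $S\ge0$ and $T\ge1$, let $Z$ be the scheme of length $\ell=T(2S+1)^\rho$ defined by vanishing to order $T$ along $v$ at each point of $\Gamma(S)$. Then both $\alpha(Z)$ and $\sigma(Z)$ are $\bigl(1+O(\ell^{-\eta/(2g\rho)})\bigr)\nu(\ell)$.
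\end{THM}

We do not settle the analogous question for arbitrary polynomial vector fields. Nor do we treat large multiplicities along subspaces of dimension at least two, apart from Corollary \ref{C:exp}.

The two main proofs have the same shape. We first move $Z$ by a general translation, at the cost of one unit of degree. A linear relation among the conditions imposed by $Z$ then acts as a recurrence. If a section of slightly smaller degree vanishes on $Z$, or on a slight enlargement of it, the recurrence makes it vanish on a whole orbit.

\section{Translations}

Let $t_a:X\to X$ be the translation by $a\in G$. The map $a\mapsto t_a^*L\otimes L^{-1}$ is a morphism from the connected group $G$ to the abelian variety $\mathrm{Pic}^0(X)$ and it preserves the origin. It is therefore a homomorphism. In particular
\begin{equation}\label{E:square}
t_a^*L^n\otimes t_{-na}^*L\simeq L^{n+1}.
\end{equation}
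The following use of \eqref{E:square} goes back to the proof of Lefschetz's embedding theorem.

\begin{lemma}\label{L:move}
For every finite subscheme $Z\subset G$ and every $a\in G$,
\[
|\alpha(Z+a)-\alpha(Z)|\le1\qquad\text{and}\qquad|\sigma(Z+a)-\sigma(Z)|\le1.
\]
\end{lemma}
\begin{proof}
Restricting sections of $L^n$ to $Z+a$ amounts to restricting sections of $t_a^*L^n$ to $Z$. Choose a section of the very ample bundle $t_{-na}^*L$ with no zero on $Z$. Multiplication by it embeds $H^0(X,t_a^*L^n)$ in $H^0(X,L^{n+1})$ and is an isomorphism over $Z$. Hence $\alpha(Z)\le\alpha(Z+a)+1$ and $\sigma(Z)\le\sigma(Z+a)+1$. Now exchange $Z$ and $Z+a$.
\end{proof}

Multiplying by a section of $L$ in the same way shows that $Z$ is independent in every degree $n\ge\sigma(Z)$, and that a nonzero section vanishes on $Z$ in every degree $n\ge\alpha(Z)$.

A \emph{relation on $Z$ in degree $n$} is a linear form on $H^0(Z,L^n)$ which kills the image of $H^0(X,L^n)$. It is the sum of its components at the points of $Z$. As $a$ varies, the restriction maps to $Z+a$ form a morphism of vector bundles on $G$. Thus the set of $a$ for which $Z+a$ is independent in degree $n$ is Zariski open. If this set is empty, there is a nonzero relation on $Z+a$ depending rationally on $a$.

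\section{Contact with a one-parameter subgroup}

In this section $\exp(\C v)$ is Zariski dense in $G$.

\subsection{Wronskians at several points}
For a single point, the next lemma amounts to the nonvanishing of the Wronskian that defines the extactic divisor, cf.\ \cite{Pe} and \cite[\S3.1]{FP}.

\begin{lemma}\label{L:wronski}
Let $\Sigma\subset G$ be finite and nonempty, let $T:\Sigma\to\Z_{\ge0}$, and let $K_a\subset H^0(X,L^n)$ be the space of sections vanishing on $Z(T)+a$. Suppose that, for general $a$, every element of $K_a$ vanishes on $Z(T+1)+a$. Then $K_a=0$ for general $a$.
\end{lemma}
\begin{proof}
Take $a$ in a dense open set on which the hypothesis holds and $\dim K_a$ is constant. For $z$ in a small disc, the spaces $K_{a+\exp zv}$ form a holomorphic subbundle of the trivial bundle with fibre $H^0(X,L^n)$. Let $z\mapsto s_z$ be a section of this subbundle. For $x\in\Sigma$, trivialize $L$ near $x+a$ and put
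\[
F_x(z,t)=s_z(x+a+\exp tv).
\]
By hypothesis $(t-z)^{T(x)+1}$ divides $F_x$, so $(t-z)^{T(x)}$ divides $\partial F_x/\partial z$. This says that $ds_z/dz\in K_{a+\exp zv}$. The subbundle is stable under $d/dz$, hence constant. Any $s\in K_a$ therefore vanishes at $x+a+\exp zv$ for all small $z$. These points are Zariski dense, so $s=0$.
\end{proof}

\begin{prop}\label{P:flow}
Let $T:\Sigma\to\Z_{\ge1}$ and $m\ge\sigma(\Sigma)$. If no translate of $Z(T)$ is independent in degree $m$, then
\[
\alpha\bigl(Z(T-1)+a\bigr)>m-\sigma(\Sigma)\qquad\text{for general } a\in G.
\]
\end{prop}
\begin{proof}
Among the functions $0\le T_0\le T$ such that no translate of $Z(T_0)$ is independent in degree $m$, choose a minimal one. Its support $\Sigma_0$ is nonempty. For general $a$ the following two properties hold, by openness. The set $\Sigma+a$ is independent in degree $\sigma(\Sigma)$. The scheme $Z(T_0)+a$ becomes independent in degree $m$ when any one positive value of $T_0$ is lowered by one.

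Fix such an $a$ and a nonzero relation $\sum_{x\in\Sigma_0}\phi_x$ on $Z(T_0)+a$ in degree $m$. After trivializing $L$, the component $\phi_x$ is a linear form on $\C[t]/(t^{T_0(x)})$. The second property gives $\phi_x(t^{T_0(x)-1})\ne0$ for every $x\in\Sigma_0$.

Let $s\in H^0(X,L^{m-\sigma(\Sigma)})$ satisfy $\ord_{y+a}s\ge T_0(y)-1$ for all $y\in\Sigma_0$. Given $x\in\Sigma_0$, choose a section $f$ of $L^{\sigma(\Sigma)}$ which is nonzero at $x+a$ and zero at the other points of $\Sigma+a$. Applied to $fs$, the relation reduces to $\phi_x(fs)=0$. Hence $\ord_{x+a}s\ge T_0(x)$.

Lemma \ref{L:wronski} now applies to the function $T_0-1$ on $\Sigma_0$, and shows that $s=0$ when $a$ is general. Since $T_0\le T$, the proposition follows.
\end{proof}

\subsection{The multiplicity estimate}

\begin{proof}[Proof of Theorem \ref{T:flow}]
For (1), put $T(x)=\ord_xs+1$ and $m=n+\sigma(\Sigma)+1$. If $\sum T(x)>h(m)$, no translate of $Z(T)$ is independent in degree $m$. Proposition \ref{P:flow} and Lemma \ref{L:move} then give $\alpha(Z(T-1))>n$. This is absurd, because $s$ vanishes on $Z(T-1)$.

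For (2), we may assume that $T\ne0$. Discarding the points where $T$ vanishes does not increase $\sigma(\Sigma)$, so we may also assume that $T\ge1$. Suppose that $Z(T)$ is not independent in degree $n$. By Lemma \ref{L:move} none of its translates is independent in degree $n-1$. By Proposition \ref{P:flow}, the sections of $L^{n-1-\sigma(\Sigma)}$ restrict injectively to some translate of $Z(T-1)$. Thus $h(n-1-\sigma(\Sigma))<\sum T(x)$, contrary to the hypothesis.
\end{proof}

\begin{remark}
When $\Sigma$ is a point, the proof of (1) only requires $L$ to have a nonzero section. So on a principally polarized abelian variety of dimension $g$, a translate of a dense one-parameter subgroup has contact at most $2^g-1$ with the theta divisor $\Theta$ at any point. The corresponding B\'ezout number is $\Theta^g=g!$.
\end{remark}

\section{Interpolation up to a constant}

From now on $\Gamma$ is stable, and we set
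\[
\kappa=\frac{\rho}{g}+\frac1{g^2}.
\]
We need an interpolation estimate for sets of arbitrary shape. Its constant is irrelevant, and the methods are standard. Lemma \ref{L:finite} uses the descending chain argument of \cite{MW} and the stabilizer argument of \cite{Ph}. Lemma \ref{L:rough} deduces interpolation from a vanishing theorem, as in \cite{EV,FN}.

\subsection{Common zeros of translates}
We use B\'ezout's theorem in the following form: for $m\ge1$, the base locus of a linear subsystem of $|L^m|$ has at most $em^k$ irreducible components of codimension $k$. Indeed, each of them is a component of the intersection of $k$ general members, and the degrees of the components of that intersection add up to at most $em^k$.

\begin{lemma}\label{L:finite}
Let $u\ge g$ and $m\ge 0$ be integers with $e(m+1)<\lfloor u/g\rfloor^{\kappa}$, and let $s\in H^0(X,L^m)$ be nonzero. Then there are only finitely many $z\in G$ such that $s$ vanishes on $z+\Gamma(u)$.
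\end{lemma}
\begin{proof}
For $F\subset G$, let $D(F)$ be the set of $z\in G$ such that $s$ vanishes on $z+F$. It is cut out in $G$ by the products of $t_a^*s$, $a\in F$, with the sections of $t_{-ma}^*L$. By \eqref{E:square} these are sections of $L^{m+1}$. So $D(F)$ has at most $e(m+1)^k$ components of codimension $k$.

Suppose that $D(\Gamma(u))$ is infinite, so that $g\ge2$. Put $w=\lfloor u/g\rfloor$ and $D_j=D(\Gamma(jw))$. The $g$ sets $D_0\supset\dots\supset D_{g-1}$ have dimensions between $1$ and $g-1$. Hence $\dim D_j=\dim D_{j+1}$ for some $j$. Let $V$ be a component of $D_{j+1}$ of this dimension. For every $\gamma\in\Gamma(w)$, the translate $V+\gamma$ is a component of $D_j$. Let $H\neq G$ be the identity component of the stabilizer of $V$.

If $H=0$, the stabilizer is finite. As $\Gamma$ is torsion free, the translates $V+\gamma$ are distinct. Therefore $w^\rho\le e(m+1)^{g-1}$, and $\rho/(g-1)\ge\kappa$.

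If $H\ne0$, let $k$ be its codimension and let $r=\rho-\rank(\Gamma\cap H)$. Stability gives $gr\ge\rho k+1$, so $r/k\ge\kappa$. The set
\[
\{b\in G: V+b\subset D_j\}=D\bigl(V+\Gamma(jw)\bigr)
\]
is a finite union of cosets of $H$, since $D_j$ has finitely many components. It contains $\Gamma(w)$. Some $r$ of the $\gamma_i$ are independent modulo $H$, so $\Gamma(w)$ meets at least $w^r$ cosets. Therefore $w^r\le e(m+1)^k$.

In both cases $w^\kappa\le e(m+1)$, a contradiction.
\end{proof}

\subsection{Separating jets}
Fix an integer $c_0\ge0$ such that $L^{c_0}\otimes K_X^{-1}$ is ample. We use Nadel's vanishing theorem in the form \cite[Corollary 9.4.15]{La}. If $\mathfrak a\ne0$ is an ideal sheaf, $\mathfrak a\otimes L^{m}$ is globally generated and $c$ is a positive integer, then the multiplier ideal $\mathcal J(\mathfrak a^c)$ satisfies
\[
H^1\bigl(X,L^n\otimes\mathcal J(\mathfrak a^c)\bigr)=0\qquad\text{for } n\ge cm+c_0 .
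\]

\begin{lemma}\label{L:rough}
Let $E\subset G$ be a finite set, and let $Y$ be a subscheme of length $\lambda\ge1$ supported at the origin. Suppose that $u\ge g$ and $m$ satisfy
\[
h(m)>|E+\Gamma(u)|\qquad\text{and}\qquad e(m+1)<\lfloor u/g\rfloor^\kappa .
\]
Then $\sigma(Y+E)\le(g+\lambda-1)(m+1)+c_0$.
\end{lemma}
\begin{proof}
Choose a nonzero $s\in H^0(X,L^m)$ vanishing on $E+\Gamma(u)$. Let $\mathfrak a$ be the ideal sheaf generated by the sections $t_\gamma^*s$ with $\gamma\in\Gamma(u)$. By \eqref{E:square}, $\mathfrak a\otimes L^{m+1}$ is globally generated. The zero set of $\mathfrak a$ contains $E$, and it meets $G$ in a finite set by Lemma \ref{L:finite}.

Let $\mathcal J=\mathcal J(\mathfrak a^{g+\lambda-1})$. It is trivial off the zero set of $\mathfrak a$, and for $x\in E$ we have
\[
\mathcal J\subset\mathcal J(\mathfrak m_x^{g+\lambda-1})=\mathfrak m_x^\lambda .
\]
So the points of $E$ are isolated in the scheme defined by $\mathcal J$, and this scheme contains $Y+E$. The vanishing of $H^1(X,L^n\otimes\mathcal J)$ now gives the result.
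\end{proof}

\section{Finitely generated subgroups}

Let $Y$ be a subscheme of length $\lambda\ge1$ supported at the origin. Write $A=\mathcal O(Y)$ and $Z_S=Y+\Gamma(S)$. By translation, each $H^0(Y+z,L^n)$ with $z\in G$ is a free $A$-module of rank one.

\subsection{Propagation of zeros}
In Proposition \ref{P:flow}, the conditions to be gained at each step were carried by the fixed set $\Sigma$. Here they are carried by the boundary of a neighborhood of the support of a relation. We choose the radius of the neighborhood so that this boundary is small.

\begin{prop}\label{P:box}
Let $S\ge0$, $u\ge g$ and $J\ge1$ be integers, and put $R=J(2u+1)$. Suppose that the integer $m_0$ satisfies
\begin{equation}\label{E:hyp}
h(m_0)>\frac{\lambda\,|\Gamma(S+R)|}{J}\qquad\text{and}\qquad e(m_0+1)<\lfloor u/g\rfloor^\kappa .
\end{equation}
Then, with $q=(g+\lambda-1)(m_0+1)+c_0$,
\[
\sigma(Z_S)\le\alpha(Z_{S+R})+q+2 .
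\]
\end{prop}
\begin{proof}
Put $m=\sigma(Z_S)-2$. We may assume that $m\ge q$. By Lemma \ref{L:move} no translate of $Z_S$ is independent in degree $m$. So there is a nonzero relation
\[
\phi(a)=\sum_{x\in\Gamma(S)}\phi_x(a)
\]
on $Z_S+a$ in degree $m$ which depends rationally on $a$. Here $\phi_x(a)$ is a linear form on $H^0(Y+x+a,L^m)$. Set $\phi_x=0$ for the other $x\in\Gamma$.

\smallskip\noindent\emph{Step 1: thickening the support.}
For $x\in\Gamma$ and an integer $\tau\ge0$, consider the ideal
\[
I^\tau_x(a)=\{b\in A:\ b\cdot\phi_{x-\gamma}(a+\gamma)=0\ \text{ for all }\gamma\in\Gamma(\tau)\}.
\]
All the linear forms in this definition live on $H^0(Y+x+a,L^m)$. The colength of $I_x^\tau(a)$ is the rank of a matrix depending rationally on $a$. Let $\ell^\tau(x)$ be its generic value.

Remove from $G$ countably many proper closed subsets, together with their translates by $\Gamma$. We obtain a nonempty $\Gamma$-invariant set $G^\circ$ on which $\phi$ is defined and all these colengths take their generic values. From now on $a\in G^\circ$.

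The definition gives, for $k\ge0$ and $\delta\in\Gamma(k)$,
\begin{equation}\label{E:shift}
I^{\tau+k}_x(a)\subset I^\tau_{x-\delta}(a+\delta),\qquad\text{hence}\qquad \ell^{\tau}(x-\delta)\le\ell^{\tau+k}(x).
\end{equation}
The function $\ell^\tau$ is nonzero, is at most $\lambda$, and is supported on $\Gamma(S+\tau)$. Thus $\Lambda(\tau)=\sum_x\ell^\tau(x)$ is nondecreasing and $\Lambda(R)\le\lambda|\Gamma(S+R)|$.

\smallskip\noindent\emph{Step 2: a small boundary.}
Cut $[0,R]$ into $J$ intervals of length $2u+1$. On one of them, which we write as $[\tau-u,\tau+u+1]$, the function $\Lambda$ increases by at most $\Lambda(R)/J$. Fix this $\tau$ and put
\[
E=\{x\in\Gamma:\ \ell^{\tau}(x)<\ell^{\tau+1}(x)\}.
\]
If $x\in E$ and $y\in x+\Gamma(u)$, then \eqref{E:shift} gives
\[
\ell^{\tau-u}(y)\le\ell^\tau(x)<\ell^{\tau+1}(x)\le\ell^{\tau+u+1}(y).
\]
Consequently
\[
|E+\Gamma(u)|\le\Lambda(\tau+u+1)-\Lambda(\tau-u)<h(m_0).
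\]
By Lemma \ref{L:rough}, the scheme $Y+E+a$ is independent in degree $q$ for every $a$.

\smallskip\noindent\emph{Step 3: crossing the boundary.}
Let $K^\tau_a$ be the space of $s\in H^0(X,L^{m-q})$ such that
\[
s|_{Y+x+a}\in I_x^\tau(a)\cdot H^0(Y+x+a,L^{m-q})\qquad\text{for all }x\in\Gamma,
\]
and define $K^{\tau+1}_a$ in the same way. We claim that $K^\tau_a=K_a^{\tau+1}$.

Let $s\in K_a^\tau$ and $\gamma\in\Gamma(\tau+1)$. Write $\psi_x=\phi_{x-\gamma}(a+\gamma)$ for the component of $\phi(a+\gamma)$ at $x+a$. For every $f\in H^0(X,L^q)$ we have
\[
\sum_{x}\psi_x(fs)=0 .
\]
If $x\notin E$, then $I^\tau_x(a)=I_x^{\tau+1}(a)$. This ideal kills $\psi_x$, so $\psi_x(fs)=0$. Only the terms with $x\in E$ remain.

By Step 2 the restriction of $f$ to $Y+E+a$ is arbitrary. So for each $x\in E$, the form $\psi_x$ vanishes on all multiples of $s|_{Y+x+a}$. In a local trivialization, this says that the element of $A$ representing $s$ kills $\psi_x$. This holds for every $\gamma\in\Gamma(\tau+1)$, so that element lies in $I_x^{\tau+1}(a)$. The claim follows.

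\smallskip\noindent\emph{Step 4: conclusion.}
By Step 3 and \eqref{E:shift},
\[
K_a^\tau=K_a^{\tau+1}\subset K^\tau_{a+\delta}\qquad\text{for all }\delta\in\Gamma(1).
\]
As $G^\circ$ is $\Gamma$-invariant we can iterate, and the inclusion holds for all $\delta\in\Gamma$. Choose $x_0$ with $\ell^\tau(x_0)>0$. Every $s\in K_a^\tau$ then vanishes on the Zariski dense set $x_0+a+\Gamma$, so $K_a^\tau=0$.

Since $\tau\le R$, every section of $L^{m-q}$ vanishing on $Z_{S+R}+a$ belongs to $K^\tau_a$. Hence $\alpha(Z_{S+R}+a)>m-q$, and Lemma \ref{L:move} gives $\alpha(Z_{S+R})\ge m-q$.
\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Theorem \ref{T:box}]
We have $\sigma(Z)\le\ell-1$ because $L$ is very ample. Together with \eqref{E:trivial}, this allows us to assume that $S$ is large in terms of $X$, $L$ and $\rho$. Write $\nu=\nu(\ell)$, which has the order of magnitude of $(\lambda S^\rho)^{1/g}$. Put
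\[
\theta=2g\eta=\frac1{6\rho g},\qquad u=\lceil S^{1-2\theta}\rceil,\qquad J=\lceil S^{\theta}\rceil .
\]
Then $R=O(S^{1-\theta})$. Let $m_0$ be the least integer satisfying the first inequality in \eqref{E:hyp}. Since $\lambda\le S^\eta\le S^\theta$,
\[
m_0+1=O\bigl((\lambda S^{\rho-\theta})^{1/g}\bigr)=O(S^{\rho/g}).
\]
From $2\theta<1/(\rho g+1)$ we get $(1-2\theta)\kappa>\rho/g$. So the second inequality in \eqref{E:hyp} holds for large $S$. Moreover
\[
q+2=O(\lambda\,\nu\, S^{-\theta/g})=O(\nu S^{-\eta}).
\]

The conditions \eqref{E:hyp} remain true with $S-R$ in place of $S$ and the same $u$, $J$, $m_0$. The lengths of $Z_{S\pm R}$ are $(1+O(S^{-\theta}))\ell$. Two applications of Proposition \ref{P:box}, combined with \eqref{E:trivial}, give
\begin{align*}
\sigma(Z_S)&\le\alpha(Z_{S+R})+q+2\le\nu+O(\nu S^{-\eta}),\\
\alpha(Z_S)&\ge\sigma(Z_{S-R})-q-2\ge\nu-O(\nu S^{-\eta}).
\end{align*}
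The two remaining inequalities are \eqref{E:trivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:both}]
If $T\le S^\eta$, then $\ell=O(S^{2\rho})$ and Theorem \ref{T:box} gives the result.

Suppose that $T>S^\eta$, so that $\ell=O(T^{2\rho/\eta})$. Theorem \ref{T:box} with $\lambda=1$ shows that
\[
\sigma(\Gamma(S))+1=O\bigl(|\Gamma(S)|^{1/g}\bigr)=O\bigl(T^{-1/g}\nu(\ell)\bigr),
\]
and this is also true for $S=0$. By Theorem \ref{T:flow} and \eqref{E:trivial}, both $\alpha(Z)$ and $\sigma(Z)$ differ from $\nu(\ell)$ by at most $\sigma(\Gamma(S))+O(1)$. Finally $T^{-1/g}=O(\ell^{-\eta/(2g\rho)})$.
\end{proof}

\subsection{Exponential sums}
For vector groups, the interpolation half of Theorem \ref{T:box} is dual to a multiplicity estimate with several derivations.

\begin{cor}\label{C:exp}
Let $\Gamma\subset\C^g$ be stable and let $N=(2S+1)^\rho$. At any point of $\C^g$, the largest multiplicity of a nonzero sum
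\[
F(z)=\sum_{\gamma\in\Gamma(S)}c_\gamma \exp\langle\gamma,z\rangle
\]
is $\bigl(1+O(S^{-\eta})\bigr)(g!\,N)^{1/g}$.
\end{cor}
\begin{proof}
Translating $z$ only rescales the coefficients, so we may work at the origin. There $F$ has multiplicity greater than $n$ if and only if $\sum c_\gamma P(\gamma)=0$ for all polynomials $P$ of degree at most $n$. This says that $(c_\gamma)$ is a relation on $\Gamma(S)$ in degree $n$, for $X=\mathbb P^g$ and $L=\mathcal O(1)$. The largest multiplicity is therefore $\sigma(\Gamma(S))$, and Theorem \ref{T:box} applies.
\end{proof}

\end{document}
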